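\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dnet}{\mathcal{N}}
\newcommand{\unet}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Vin}{V^\circ}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\mincost}{\textsc{MinCost}}
\newcommand{\twocom}{\textsc{TwoCommodity}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\EXP}{\mathsf{EXP}}
\newcommand{\NEXP}{\mathsf{NEXP}}

\title{The Complexity of Flows over Time with Costs or Two Commodities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
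Flows over time are known to become $\NP$-hard once arc costs or a second commodity are added, but the exact complexity of both problems has remained open.
We settle it.
The minimum cost flow over time problem is $\PSPACE$-complete.
The fractional two-commodity flow over time problem is $\EXP$-complete, and therefore provably has no polynomial-time algorithm.
We also use a strong map argument developed for quickest transshipments to show that time and cost are interchangeable.
\end{abstract}

\section{Introduction}

In a flow over time, each arc has a transit time, and all flow must reach its destination within a given time horizon.
Such a flow is a static flow in a time-expanded network whose size is exponential in the input.
Several basic problems nevertheless have efficient algorithms.
Ford and Fulkerson~\cite{FF58} solved the \emph{maximum flow over time problem} with one static minimum cost flow.
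Hoppe and Tardos~\cite{HT00} gave a strongly polynomial algorithm for the \emph{quickest transshipment problem}, which was later accelerated for fractional solutions by Schl\"oter, Skutella and Tran~\cite{SST22} and for integral solutions by Anapolska, van den Boom, B\"using and Gersing~\cite{ABBG25}.

Two other basic problems behave differently.
The \emph{minimum cost flow over time problem} asks for a cheapest way to send a given demand within the time horizon.
Klinz and Woeginger~\cite{KW04} proved it weakly $\NP$-hard.
Recently, Kamiyama~\cite{Kam25,Kam26} has studied the case of a fixed graph and has given a hardness result for that setting.
In the \emph{multi-commodity flow over time problem}, several source-sink pairs share the capacities.
Hall, Hippler and Skutella~\cite{HHS07} proved it weakly $\NP$-hard, even for fractional flows and two commodities.
Fleischer and Skutella~\cite{FS07} developed approximation schemes for these problems.

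These results leave a wide gap, since exact solutions via time expansion take exponential time.
To the best of our knowledge, neither problem has been placed in $\NP$ or shown to be complete for any class.
In particular, it was unclear whether optimal solutions have short descriptions, as they do for quickest transshipments.
Other periodically specified problems are known to be hard for large classes~\cite{Orl81,MHSR98}.
Those results do not carry over directly, because a flow over time may leave its source whenever it likes and may wait on its way.

\subsection*{Our Contribution}

We close the gap for both problems.
All results hold both with and without storage at intermediate nodes.
\begin{itemize}
\item The minimum cost flow over time problem is $\PSPACE$-complete (Theorem~\ref{thm:pspace}). Hardness holds for acyclic unit-capacity networks in which every source-sink path has three arcs.
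\item The two-commodity flow over time problem is $\EXP$-complete for fractional flows and $\NEXP$-complete for integral flows (Theorem~\ref{thm:exp}). Hardness holds for acyclic unit-capacity networks.
\item The minimum cost can be computed in time polynomial in the input size and the marginal cost of the last flow unit, however large the time horizon is (Theorem~\ref{thm:search}).
\end{itemize}

Our proof of Theorem~\ref{thm:exchange} uses an argument of Anapolska et al.~\cite{ABBG25}, who build on Schl\"oter~\cite{Sch18}.
They delay a terminal by a unit-capacity arc of transit time $\delta$.
After restricting the domain of their submodular function, they observe that changing $\delta$ by one amounts to adding an auxiliary terminal.
This yields a strong map and hence nested minimizers.
We apply this argument to a network that is expanded in both time and cost.
It shows that the two coordinates play the same role, which gives our upper bounds for costs.
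The lower bound uses a gadget resembling theirs, namely a terminal that is delayed in cost instead of time.

\section{Preliminaries}

We write $[k]=\{0,\dots,k-1\}$ and $z^+=\max\{z,0\}$.
A \emph{dynamic network} $\dnet=(G,u,\tau,c)$ consists of a directed graph $G=(V,A)$ with $n$ nodes and $m$ arcs, capacities $u_a\in\N$, transit times $\tau_a\in\N_0$ and costs $c_a\in\N_0$.
Parallel arcs are allowed, and all numbers are encoded in binary.
No arc enters the source $s$ or leaves the sink $t$.
We set $\Vin=V\setminus\{s,t\}$.

\begin{definition}[Flow over Time]
A \emph{flow over time} with horizon $T\in\N$ consists of functions $f_a\colon\Z\to[0,u_a]$ for $a\in A$ that vanish outside $[T-\tau_a]$.
For every $v\in\Vin$, the \emph{stock}
\[
\sum_{\xi\le\theta}\Big(\sum_{a\text{ enters }v}f_a(\xi-\tau_a)-\sum_{a\text{ leaves }v}f_a(\xi)\Big)
\]
must be nonnegative for all $\theta$ and zero for $\theta=T-1$.
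The flow is \emph{without storage} if all stocks are always zero.
Its \emph{value} $|f|$ is the total flow leaving $s$, and its \emph{cost} is $c(f)=\sum_a\sum_\theta c_af_a(\theta)$.
\end{definition}

For fractional flows, this model is equivalent to the continuous-time model, as one sees by averaging flow rates over unit intervals (cf.~\cite{FT98}).
We study the following two decision problems.
Each has one version that allows storage and one that forbids it.

\begin{definition}[\mincost]
Given $\dnet$ and $T,D,C\in\N$, decide whether there is a flow over time with horizon $T$, value $D$ and cost at most $C$.
\end{definition}

\begin{definition}[\twocom]
Given $(G,u,\tau)$, a horizon $T$ and two triples $(s_i,t_i,D_i)$, decide whether there are $s_i$-$t_i$-flows over time $f^i$ of value $D_i$ with $f^1_a(\theta)+f^2_a(\theta)\le u_a$ for all $a$ and $\theta$.
\end{definition}

The \emph{time-expanded network} has nodes $(v,\theta)$ for $\theta\in[T]$.
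For each $a=(v,w)$ and $\theta\in[T-\tau_a]$, it has an arc from $(v,\theta)$ to $(w,\theta+\tau_a)$ with capacity $u_a$ and cost $c_a$.
If storage is allowed, it also has uncapacitated arcs of cost zero from $(v,\theta)$ to $(v,\theta+1)$ for $v\in\Vin$.
Flows over time are exactly the static flows from the copies of $s$ to the copies of $t$.
Hence, the answer to \mincost{} does not change if we require integrality.

If $G$ is acyclic, such a static flow decomposes into weighted paths, which we call \emph{trajectories}.
A trajectory follows an $s$-$t$-path $P$ in $G$, has a \emph{departure time} $\theta\ge0$, and waits for $W\ge0$ steps in total.
It arrives at time $T-1-\theta'$, where we call $\theta'\ge0$ its \emph{reserve}.
Thus,
\begin{equation}\label{eq:trajectory}
\theta+\tau(P)+W+\theta'=T-1 .
\end{equation}

\subsection*{Strong Maps}

A set function $g$ is \emph{submodular} if $g(X\cup Y)+g(X\cap Y)\le g(X)+g(Y)$ for all $X,Y$.
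The capacity of the arcs leaving a node set is an example.
The intersection of all minimizers of a submodular function is again a minimizer, the \emph{minimal minimizer}.

\begin{definition}[Strong Map]
For submodular functions $g,g'$ on the same finite ground set, we write $g\sqsubset g'$ if $g'(Y)-g'(X)\le g(Y)-g(X)$ whenever $X\subseteq Y$.
\end{definition}

\begin{lemma}[Nested Minimizers \cite{Top78}]\label{lem:topkis}
If $g\sqsubset g'$, then the minimal minimizer of $g$ is contained in that of $g'$.
\end{lemma}

\subsection*{Tools from Complexity Theory}

A \emph{bounded one-counter automaton} consists of a finite state set $Q$, a bound $H\in\N$ given in binary, and transitions $(q,d,r)\in Q\times\Z\times Q$ with $|d|<H$.
Its \emph{configurations} are the pairs in $Q\times[H]$.
A transition $(q,d,r)$ leads from $(q,\theta)$ to $(r,\theta+d)$, provided that $\theta+d\in[H]$.

\begin{theorem}[Counter Reachability \cite{FJ15}]\label{thm:counter}
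Given a bounded one-counter automaton and states $q_0,q_1$, it is $\PSPACE$-complete to decide whether $(q_1,0)$ is reachable from $(q_0,0)$.
\end{theorem}

The automata in~\cite{FJ15} may also compare the counter with constants.
This makes no difference: the test $\theta\ge g$ is simulated by subtracting and then adding $g$, and the test $\theta\le g$ by adding and then subtracting $H-1-g$.

\begin{theorem}[Matching in Small Space \cite{FGT21,Bor77}]\label{thm:matching}
One can decide deterministically in space $\log^{\mathcal{O}(1)}\nu$ whether a bipartite graph with $\nu$ vertices has a perfect matching.
\end{theorem}

Here, Fenner, Gurjar and Thierauf~\cite{FGT21} provide uniform circuits of quasi-polynomial size and depth $\mathcal{O}(\log^2\nu)$, and Borodin's simulation~\cite{Bor77} turns depth into space.

\section{Restricting the Domains of Cuts}\label{sec:domains}

We first replace the demand by a price $\lambda\in\N_0$ that is earned for each unit of flow.
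The \emph{profit} $p(\lambda)$ is the maximum of $\lambda|f|-c(f)$ over all flows without storage, and $\bar p(\lambda)$ is the maximum when storage is allowed.
Clearly, $p(0)=\bar p(0)=0$.
We express both quantities by cuts in a network that records elapsed time and accumulated cost.
Expanding a graph along its costs is known from the work of Kao, Lam, Sung and Ting~\cite{KLST01} on weighted bipartite matchings.

\begin{definition}[Doubly Expanded Network]
For a \emph{box} $I=\{z\in\Z^2: l\le z\le r\}$, the network $\unet(I)$ has node set $V\times I$.
For each arc $a=(v,w)$, it has an arc of capacity $u_a$ from $(v,z)$ to $(w,z+(\tau_a,c_a))$ whenever both nodes exist.
The copies of $s$ are its sources, and the copies of $t$ are its sinks.
For $Y\subseteq\Vin\times I$, let $\kappa_I(Y)$ be the capacity of the arcs leaving $Y\cup(\{s\}\times I)$.
\end{definition}

Let $e_1=(1,0)$ and $e_2=(0,1)$.
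A set $Y\subseteq\Vin\times I$ is \emph{$e$-closed} if $(v,z)\in Y$ and $z+e\in I$ imply $(v,z+e)\in Y$.

\begin{lemma}\label{lem:dual}
Let $\lambda\ge1$ and $I=[T]\times[\lambda]$.
Then $p(\lambda)$ is the minimum of $\kappa_I$ over the $e_2$-closed sets, and $\bar p(\lambda)$ is the minimum over the sets that are both $e_1$-closed and $e_2$-closed.
\end{lemma}

\begin{proof}
By linear programming duality in the time-expanded network, $p(\lambda)$ is the minimum of
\begin{equation}\label{eq:dual}
\sum_{a=(v,w)}\ \sum_{\theta\in[T-\tau_a]}u_a\big(\pi(w,\theta+\tau_a)-\pi(v,\theta)-c_a\big)^+
\end{equation}
over all potentials $\pi$ with $\pi(s,\cdot)=0$ and $\pi(t,\cdot)=\lambda$.
For $\bar p(\lambda)$, the storage arcs add the constraints $\pi(v,\theta+1)\le\pi(v,\theta)$ for $v\in\Vin$.
By total unimodularity, we may assume that $\pi$ is integral.
Truncating $\pi$ to $[0,\lambda]$ preserves the constraints and, as $c\ge0$, increases no term of~\eqref{eq:dual}.

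The remaining potentials correspond one-to-one to the $e_2$-closed sets via
$Y_\pi=\{(v,(\theta,j))\in\Vin\times I: j\ge\pi(v,\theta)\}$.
The copy of $a=(v,w)$ starting at position $(\theta,j)$ is counted in $\kappa_I(Y_\pi)$ if and only if $\pi(v,\theta)\le j<\pi(w,\theta+\tau_a)-c_a$.
Summing over $j$ shows that $\kappa_I(Y_\pi)$ equals~\eqref{eq:dual}.
Finally, the storage constraints say precisely that $Y_\pi$ is $e_1$-closed.
\end{proof}

We want to drop both closedness conditions.
To this end, we compare the cut functions of different boxes, which requires a common ground set.
Fix a box $J$, and let $\capa(X)$ be the capacity of the arcs of $\unet(J)$ leaving $X\subseteq V\times J$.
For a box $I\subseteq J$ with corners $l\le r$, define
\[
Z_I=\{(s,z): z\in J,\ z\ge l\}\cup\{(t,z): z\in J,\ z\not\le r\},
\qquad
g_I(Y)=\capa(Y\cup Z_I)\quad\text{for }Y\subseteq\Vin\times J .
\]
Thus, $g_I$ is submodular and depends on $I$ only through the set $Z_I$ of terminals on the source side.
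Restricting its domain recovers $\kappa_I$.

\begin{lemma}\label{lem:restrict}
If $X$ is the minimal minimizer of $g_I$, then $X\cap(\Vin\times I)$ is the minimal minimizer of $\kappa_I$.
\end{lemma}

\begin{proof}
We make two observations.
\begin{enumerate}
\item Since $Z_I\cap(V\times I)=\{s\}\times I$, we have $g_I(Y)\ge\kappa_I(Y\cap(\Vin\times I))$ for every $Y\subseteq\Vin\times J$.
\item For $Y\subseteq\Vin\times I$, let $\hat Y=Y\cup\{(v,z)\in\Vin\times J: z\ge l,\ z\not\le r\}$. Then $g_I(\hat Y)=\kappa_I(Y)$.
\end{enumerate}
To see the second one, consider an arc from $(v,z)$ to $(w,z')$ that leaves $\hat Y\cup Z_I$.
As $v\ne t$, we have $l\le z\le z'$.
As $w\ne s$ and $(w,z')\notin\hat Y\cup Z_I$, we have $z'\le r$.
So the arc belongs to $\unet(I)$.

It follows that $g_I$ and $\kappa_I$ have the same minimum, and that $X\cap(\Vin\times I)$ minimizes $\kappa_I$.
If $Y$ is any minimizer of $\kappa_I$, then $\hat Y$ minimizes $g_I$.
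Hence, $X\subseteq\hat Y$ and $X\cap(\Vin\times I)\subseteq Y$.
\end{proof}

\section{Strong Maps in Time and Cost}\label{sec:strong}

On the common ground set, moving a box back by one step in either coordinate only adds terminals to the source side.
This is the situation in which the argument of Anapolska et al.~\cite{ABBG25} applies.

\begin{lemma}\label{lem:strong}
Let $e\in\{e_1,e_2\}$, and let $J$ contain both $I$ and $I'=I-e$. Then $g_I\sqsubset g_{I'}$.
\end{lemma}

\begin{proof}
If $z\ge l$, then $z\ge l-e$, and if $z\not\le r$, then $z\not\le r-e$.
Hence, $Z_I\subseteq Z_{I'}$.
For $X\subseteq Y\subseteq\Vin\times J$, the sets $Y\cup Z_I$ and $X\cup Z_{I'}$ have union $Y\cup Z_{I'}$ and intersection $X\cup Z_I$.
Submodularity of $\capa$ gives $g_{I'}(Y)+g_I(X)\le g_I(Y)+g_{I'}(X)$.
\end{proof}

The minimizers for $I$ and $I'$ are therefore nested.
Since they are also translates of each other, we obtain closedness for free.

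\begin{theorem}[Exchange of Time and Cost]\label{thm:exchange}
Let $\lambda\ge1$ and $I=[T]\times[\lambda]$.
Then both $p(\lambda)$ and $\bar p(\lambda)$ equal the maximum flow value in $\unet(I)$.
In particular, the profit does not change if transit times are swapped with costs and $T$ is swapped with $\lambda$.
\end{theorem}

\begin{proof}
Let $e\in\{e_1,e_2\}$ and $I'=I-e$, and let $Y$ and $Y'$ be the minimal minimizers of $\kappa_I$ and $\kappa_{I'}$.
Translation by $e$ is an isomorphism from $\unet(I')$ to $\unet(I)$, so $(v,z)\in Y'$ if and only if $(v,z+e)\in Y$.

Suppose that $(v,z)\in Y$ and $z+e\in I$, that is, $z\in I'$.
By Lemma~\ref{lem:restrict}, $(v,z)$ lies in the minimal minimizer of $g_I$.
By Lemmas~\ref{lem:topkis} and~\ref{lem:strong}, it also lies in the minimal minimizer of $g_{I'}$.
Lemma~\ref{lem:restrict} now gives $(v,z)\in Y'$, and thus $(v,z+e)\in Y$.

So $Y$ is closed in both directions, and Lemma~\ref{lem:dual} yields $p(\lambda)=\bar p(\lambda)=\min\kappa_I$.
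The max-flow min-cut theorem gives the first claim.
The second holds because the definition of $\unet(I)$ is symmetric in the two coordinates.
\end{proof}

The equality $p=\bar p$ reflects the known fact that storage does not reduce costs~\cite{FS07}.
What we need in the next section is that the costs have disappeared from the objective.

\section{A Parametric Search over Prices}\label{sec:search}

Let $D_{\max}$ be the maximum value of a flow over time.
It is the same with and without storage and can be computed in polynomial time~\cite{FF58}.
For $0\le D\le D_{\max}$, let $\gamma(D)$ be the minimum cost of a flow of value $D$ in the chosen storage model.

By the successive shortest path algorithm, $\gamma$ is convex and piecewise linear with integral breakpoints.
Each slope is the cost of a simple path in a residual network with $nT$ nodes.
As $\gamma\ge0=\gamma(0)$, the slopes are therefore integers between $0$ and $\Lambda=nT\max_ac_a$.
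By Theorem~\ref{thm:exchange}, we have $p(\lambda)=\max_D(\lambda D-\gamma(D))$ in both models.
Hence, for every integer $1\le D\le D_{\max}$,
\begin{equation}\label{eq:conjugate}
\gamma(D)=\max_{\lambda\in\N_0}\big(\lambda D-p(\lambda)\big),
\end{equation}
and the smallest maximizer is the \emph{marginal cost} $\lambda^*=\gamma(D)-\gamma(D-1)\le\Lambda$.

\begin{theorem}\label{thm:search}
The value $\gamma(D)$ can be found by $\mathcal{O}(\log(\lambda^*+2))$ static minimum cost flow computations in networks with $\mathcal{O}((n+m)(\lambda^*+1))$ nodes and arcs.
\end{theorem}

\begin{proof}
For $\lambda\ge1$, expand $\dnet$ in cost only.
That is, take the nodes $V\times[\lambda]$, and for $a=(v,w)$ and $j\in[\lambda-c_a]$, add an arc from $(v,j)$ to $(w,j+c_a)$ with capacity $u_a$ and transit time $\tau_a$.
Merge the copies of $s$, and merge the copies of $t$.
Up to this merging, the time expansion of the resulting network is $\unet([T]\times[\lambda])$.
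By Theorem~\ref{thm:exchange}, $p(\lambda)$ is the value of a maximum flow over time in it, which takes one static minimum cost flow~\cite{FF58}.

The function $\lambda\mapsto\lambda D-p(\lambda)$ is concave, so $p(\lambda+1)-p(\lambda)\ge D$ holds if and only if $\lambda\ge\lambda^*$.
Doubling followed by bisection finds $\lambda^*$ with $\mathcal{O}(\log(\lambda^*+2))$ such tests, all at prices $\mathcal{O}(\lambda^*+1)$.
We return $\lambda^*D-p(\lambda^*)$.
\end{proof}

The marginal cost can be exponential in the input size.
In that case, we can still avoid storing the expanded network.

\begin{lemma}\label{lem:member}
\mincost{} is in $\PSPACE$.
\end{lemma}

\begin{proof}
We reject if $D>D_{\max}$.
Otherwise, by~\eqref{eq:conjugate}, we must accept if and only if $p(\lambda)\ge\lambda D-C$ for all $\lambda\in\{1,\dots,\Lambda\}$.
We try these prices one after another.
It remains to decide in polynomial space whether $p(\lambda)\ge k$ for an integer $k\ge1$ of polynomial length.

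Split each arc of $\unet([T]\times[\lambda])$ into parallel arcs of capacity one.
By Theorem~\ref{thm:exchange}, we have to decide whether there are $k$ arc-disjoint paths from the sources to the sinks.
We use the standard reduction to bipartite matching.
Create a left vertex $a^L$ and a right vertex $a^R$ for each unit arc $a$, and $k$ extra vertices on each side.
Join
\begin{itemize}
\item $a^L$ to $a^R$, and $a^L$ to $b^R$ whenever $b$ starts where $a$ ends,
\item each extra left vertex to $b^R$ whenever $b$ leaves a source, and
\item each extra right vertex to $a^L$ whenever $a$ enters a sink.
\end{itemize}
Given $k$ arc-disjoint paths, we match along the paths and match each unused arc to itself.
Conversely, given a perfect matching, start at an extra left vertex.
Whenever the current left vertex is matched to some $b^R$, traverse $b$ and continue from $b^L$.
No arc is traversed twice, not even from different starting vertices, so we obtain $k$ arc-disjoint walks from sources to sinks.

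The bipartite graph has singly exponential size, and each entry of its adjacency matrix can be computed in polynomial space.
We run the algorithm of Theorem~\ref{thm:matching} on it and recompute entries whenever they are read.
\end{proof}

\section{Hardness of Minimum Cost Flows over Time}\label{sec:hardness}

A unit-capacity arc into the sink with transit time $\delta$ must be entered $\delta$ steps ahead of the deadline.
We also use a mirror image of this gadget: an arc out of the source with cost $\delta$, which stops being profitable $\delta$ steps early.
For this to work, price and time have to run out at the same rate.
We therefore set the price equal to the horizon and give all inner arcs the same sum of transit time and cost.
This corresponds to a potential that drops by one in each time step, so that waiting is penalized.
We verify the construction by a direct calculation.

\begin{definition}[Counter Network]
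Consider an instance of the problem in Theorem~\ref{thm:counter}.
The \emph{counter network} has the nodes $s$, $t$,
\[
L=\{q^+:q\in Q\}\cup\{x_0\}\qquad\text{and}\qquad R=\{q^-:q\in Q\}\cup\{y_1\}.
\]
The nodes $q^+$ and $q^-$ have \emph{width} $w_{q^+}=w_{q^-}=H$, while $w_{x_0}=w_{y_1}=1$.
All arcs have capacity one and are listed below.
\begin{center}
\begin{tabular}{llcc}
\toprule
Arc & & Transit time & Cost\\
\midrule
$(s,x)$ & for $x\in L$ & $0$ & $H-w_x$\\
$(q^+,r^-)$ & for each transition $(q,d,r)$ & $H+d$ & $H-d$\\
$(q^+,q^-)$ & for $q\in Q$ & $H$ & $H$\\
$(x_0,q_0^-)$ and $(q_1^+,y_1)$ & & $H$ & $H$\\
$(y,t)$ & for $y\in R$ & $H-w_y$ & $0$\\
\bottomrule
\end{tabular}
\end{center}
We set $T=2H$, $D=|Q|H+1$, $M=|Q|H^2+1$ and $C=2HD-M$.
\end{definition}

\begin{definition}[Tight Flow]
A flow over time in the counter network is \emph{tight} if it uses no storage, each $f_{(s,x)}$ is the indicator function of $[w_x]$, and each $f_{(y,t)}$ is the indicator function of $H+[w_y]$.
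\end{definition}

Tight flows have value $D$.
The next lemma shows that the single budget $C$ enforces all of the exponentially many conditions in this definition.

\begin{lemma}\label{lem:budget}
Every flow over time $f$ in the counter network, with or without storage, satisfies $c(f)\ge2H|f|-M$.
Equality holds if and only if $f$ is tight.
\end{lemma}

\begin{proof}
Consider a trajectory on a path $P=(s,x,y,t)$ with departure time $\theta$, waiting time $W$ and reserve $\theta'$.
From the table, $c(P)+\tau(P)=4H-w_x-w_y$.
Together with~\eqref{eq:trajectory} and $T=2H$, this gives
\[
c(P)=2H-\big(w_x-\theta-\tfrac12\big)-\big(w_y-\theta'-\tfrac12\big)+W .
\]
For $x\in L$, let $z_x(\theta)$ be the weight of the trajectories through $x$ with departure time $\theta$.
For $y\in R$, let $z_y(\theta)$ be the weight of the trajectories through $y$ with reserve $\theta$.
Thus, $z_x(\theta)=f_{(s,x)}(\theta)$ and $z_y(\theta)=f_{(y,t)}(H+w_y-1-\theta)$, and these numbers lie in $[0,1]$.
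Summing over all trajectories yields
\[
c(f)\ \ge\ 2H|f|-\sum_{v\in L\cup R}\ \sum_{\theta\ge0}\big(w_v-\theta-\tfrac12\big)z_v(\theta),
\]
with equality if and only if no trajectory waits.
The coefficient of $z_v(\theta)$ is positive for $\theta\in[w_v]$ and negative for larger $\theta$.
Hence, the inner sum is at most $w_v^2/2$, with equality if and only if $z_v$ is the indicator function of $[w_v]$.
Since $\sum_vw_v^2/2=M$, the claim follows.
\end{proof}

A tight flow is a fractional perfect matching between copies of $L$ and copies of $R$.
We can thus use the usual encoding of reachability by matchings~\cite{CSV84}, with time in the role of the counter.

\begin{lemma}\label{lem:reach}
A tight flow exists if and only if $(q_1,0)$ is reachable from $(q_0,0)$.
In this case, there is an integral one.
\end{lemma}

\begin{proof}
For a configuration $\sigma=(q,\theta)$, let $\sigma^+=(q^+,\theta)$ and $\sigma^-=(q^-,H+\theta)$ be the corresponding nodes of the time-expanded network.
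In a tight flow, $(x_0,0)$ and each $\sigma^+$ send one unit along the arcs from $L$ to $R$, and $(y_1,H)$ and each $\sigma^-$ receive one unit.
No other copy of a node in $L\cup R$ carries flow.

Let $\sigma_0=(q_0,0),\dots,\sigma_k=(q_1,0)$ be a run without repeated configurations.
Send one unit from $(x_0,0)$ to $\sigma_0^-$, from $\sigma_i^+$ to $\sigma_{i+1}^-$ for each $i<k$, and from $\sigma_k^+$ to $(y_1,H)$.
For every other configuration $\sigma$, send one unit from $\sigma^+$ to $\sigma^-$.
Together with the prescribed flow on the arcs at $s$ and $t$, this is an integral tight flow.

Conversely, let $f$ be tight, and let $K$ be the set of configurations reachable from $(q_0,0)$.
Suppose that $(q_1,0)\notin K$.
The nodes $(x_0,0)$ and $\sigma^+$ for $\sigma\in K$ send $|K|+1$ units in total.
None of this flow goes to $y_1$, which receives flow only at time $H$ and hence only from $(q_1^+,0)$.
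A node $r^-$ receives flow only at times in $H+[H]$, so every transition arc that carries flow corresponds to a legal move of the automaton.
Therefore, all $|K|+1$ units go to the nodes $\sigma^-$ with $\sigma\in K$.
These nodes receive only $|K|$ units, a contradiction.
\end{proof}

This brings us to the first main result.

\begin{theorem}\label{thm:pspace}
\mincost{} is $\PSPACE$-complete, both with and without storage.
Hardness holds for acyclic unit-capacity networks in which every $s$-$t$-path has three arcs.
\end{theorem}

\begin{proof}
Membership is Lemma~\ref{lem:member}.
The counter network can be built in polynomial time.
By Lemma~\ref{lem:budget}, it has a flow of value $D$ and cost at most $C$ if and only if it has a tight flow.
Hardness follows from Lemma~\ref{lem:reach} and Theorem~\ref{thm:counter}.
\end{proof}

We record two consequences.
The second one concerns short descriptions of optimal flows.

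\begin{corollary}
\mincost{} remains $\PSPACE$-complete if $D=D_{\max}$, that is, for minimum cost maximum flows over time.
\end{corollary}

\begin{proof}
For each $x\in L$, add an arc $(x,t)$ with capacity one, transit time zero and cost $H+w_x$.
Now $D_{\max}=|L|T$, and each trajectory on a new arc costs exactly $2H$.
By Lemma~\ref{lem:budget}, a maximum flow costs at least $2H|L|T-M$, with equality if and only if its other trajectories form a tight flow.
Every tight flow extends to a maximum flow by using $(s,x)$ and $(x,t)$ at the times $w_x,\dots,T-1$.
\end{proof}

\begin{corollary}
Suppose that every instance with $D\le D_{\max}$ has an integral minimum cost flow $f$ for which $(a,\theta)\mapsto f_a(\theta)$ is computed by a Boolean circuit of size polynomial in the instance.
Then $\PSPACE=\Sigma_2^{\mathsf p}$.
\end{corollary}

\begin{proof}
If the counter network has a tight flow, then all its minimum cost flows of value $D$ are tight.
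We can thus decide counter reachability by guessing a circuit and checking that it describes a tight flow.
For each time step, this check takes polynomial time, so one universal quantifier suffices.
\end{proof}

\section{Hardness of Two-Commodity Flows over Time}\label{sec:two}

Without costs, there is no budget that rules out waiting.
Instead, we delay the terminals by unit-capacity arcs and choose each demand as large as these arcs permit.

\begin{lemma}\label{lem:nowait}
Let $G$ be acyclic, let exactly $k$ arcs leave $s$ and exactly $k$ arcs enter $t$, and let all these arcs have capacity one.
Suppose that every $s$-$t$-path has transit time at least $\ell<T$, and that $|f|=k(T-\ell)$.
Then no trajectory of $f$ waits.
Moreover, each arc leaving $s$ carries one unit for each departure time in $[T-\ell]$, and each arc entering $t$ carries one unit for each reserve in $[T-\ell]$.
\end{lemma}

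\begin{proof}
By~\eqref{eq:trajectory}, every trajectory satisfies $\theta+\theta'+W\le T-\ell-1$.
So $\theta$ and $\theta'$ lie in $[T-\ell]$, and the value $k(T-\ell)$ can only be reached if all arcs at $s$ and $t$ are used as claimed.
Then $\theta$ and $\theta'$ each have weighted average $(T-\ell-1)/2$, which forces $W=0$ throughout.
\end{proof}

We reduce from a periodic version of satisfiability, similar to those in~\cite{Orl81,MHSR98}.

\begin{definition}[Periodic Formula]
A \emph{periodic formula} consists of a length $N\in\N$ given in binary, a finite set of \emph{variables} and a finite set of \emph{clauses}.
A clause is a nonempty list of \emph{occurrences}.
Each occurrence $o$ has a variable $i$, a sign and an \emph{offset} $d_o\in\Z$ with $|d_o|<N$.

An \emph{assignment} consists of numbers $x_i(\theta)\in[0,1]$ for all variables $i$ and all $\theta\in[N]$.
The \emph{value} of $o$ at $\theta$ is $1$ if $\theta+d_o\notin[N]$.
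Otherwise, it is $x_i(\theta+d_o)$ if $o$ is positive and $1-x_i(\theta+d_o)$ if $o$ is negative.
The assignment is \emph{satisfying} if, for every clause and every $\theta\in[N]$, the values of the occurrences sum to at least one.
\end{definition}

The following lemma is a standard tableau argument, which we give in Appendix~\ref{apx:formula}.

\begin{lemma}\label{lem:formula}
It is $\EXP$-hard to decide whether a periodic formula has a satisfying assignment, and $\NEXP$-hard to decide whether it has an integral one.
\end{lemma}

Our network is a timed version of the one by Even, Itai and Shamir~\cite{EIS76}, in which the first commodity chooses the assignment and the second checks the clauses.

\begin{definition}[Formula Network]
Consider a periodic formula with $k_1$ variables and $k_2$ clauses.
All arcs of its \emph{formula network} have capacity one.
\begin{itemize}
\item For each variable $i$, there are arcs $(s_1,i^{\mathrm{in}})$ and $(i^{\mathrm{out}},t_1)$ of transit time $N$.
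Two internally disjoint paths of transit time zero lead from $i^{\mathrm{in}}$ to $i^{\mathrm{out}}$, the \emph{positive} and the \emph{negative lobe}.
\item Each occurrence $o$ has its own arc $a_o$ on the lobe of its variable and sign.
On each lobe, these arcs are pairwise node-disjoint, avoid $i^{\mathrm{in}}$ and $i^{\mathrm{out}}$, and appear in order of non-increasing offset.
\item There are $k_2$ parallel arcs $(s_2,h)$ and, for each clause $F$, a node $F$ with an arc $(F,t_2)$.
These arcs have transit time zero.
\item For each occurrence $o$ in a clause $F$, there is an arc of transit time $N+d_o$ from $h$ to the tail of $a_o$, and an arc of transit time $N-d_o$ from the head of $a_o$ to $F$.
\end{itemize}
We set $T=3N$, $D_1=k_1N$ and $D_2=k_2N$.
\end{definition}

\begin{lemma}\label{lem:network}
The formula network is a yes-instance of \twocom{} if and only if the formula has a satisfying assignment.
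The same holds for integral flows and integral assignments, and both statements hold with and without storage.
\end{lemma}

\begin{proof}
The network is acyclic.
Every $s_1$-$t_1$-path follows a single lobe and has transit time $2N$.
Every $s_2$-$t_2$-path enters a lobe at some arc $a_o$ and leaves it after an arc $a_{o'}$ that equals $a_o$ or comes later.
Its transit time is $2N+d_o-d_{o'}\ge2N$.
Hence, Lemma~\ref{lem:nowait} applies to both commodities with $\ell=2N$.

Suppose that feasible flows exist.
For each variable $i$ and each $\theta\in[N]$, one unit of the first commodity traverses the lobes of $i$ at time $N+\theta$, and this commodity uses the lobes at no other time.
Let $x_i(\theta)$ be the part on the negative lobe.
For every occurrence $o$ and every $\theta\in[N]$, we then have:
\begin{equation}\label{eq:residual}
\text{the first commodity leaves on $a_o$ at time $N+\theta+d_o$ a capacity equal to the value of $o$ at $\theta$.}
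\end{equation}
For each clause $F$ and each $\theta\in[N]$, one unit of the second commodity enters $(F,t_2)$ at time $2N+\theta$.
As it has not waited, each part of it has traversed an arc $a_o$ with $o$ in $F$ at time $N+\theta+d_o$.
By~\eqref{eq:residual}, the values of these occurrences sum to at least one.
So $x$ is satisfying, and it is integral if the flows are.

Conversely, let $x$ be satisfying.
For each $i$ and each departure time $\theta\in[N]$, send $x_i(\theta)$ units of the first commodity through the negative lobe of $i$ and $1-x_i(\theta)$ units through the positive lobe, without waiting.
Then~\eqref{eq:residual} holds.
Assign one of the arcs $(s_2,h)$ to each clause $F$.
For each $\theta\in[N]$, send one unit along it at time $\theta$, and split this unit among the occurrences of $F$ so that none receives more than its value at $\theta$.
The part for $o$ uses no lobe arc other than $a_o$ and reaches $t_2$ at time $2N+\theta$.
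By~\eqref{eq:residual}, all capacities are respected.
If $x$ is integral, no unit needs to be split.
\end{proof}

\begin{theorem}\label{thm:exp}
\twocom{} is $\EXP$-complete, and its restriction to integral flows is $\NEXP$-complete.
Both statements hold with and without storage, and hardness holds for acyclic unit-capacity networks.
In particular, \twocom{} cannot be solved in polynomial time.
\end{theorem}

\begin{proof}
Time expansion gives a linear program of exponential size, which can be solved in exponential time.
An integral solution can be guessed and checked in exponential time.
Hardness follows from Lemmas~\ref{lem:formula} and~\ref{lem:network}.
The last claim holds because $\mathsf P\ne\EXP$ by the time hierarchy theorem.
\end{proof}

\section{Conclusion and Outlook}

We have shown that adding costs to flows over time makes them $\PSPACE$-complete, and that adding a second commodity makes them $\EXP$-complete.
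For costs, the strong map argument also shows where the difficulty lies: an instance can only be hard if both the time horizon and the marginal cost are large.

Some questions remain.
Our reductions use graphs that grow with the input, so they say nothing about the fixed graphs studied in~\cite{Kam25,Kam26}.
They also leave the exact complexity for series-parallel networks open.
Finally, Theorem~\ref{thm:search} computes only the optimal cost.
Since its minimum cut describes the arcs that optimal flows must saturate or avoid, it may be possible to combine it with the algorithm of~\cite{HT00,ABBG25} to obtain an integral optimal flow in comparable time.

\appendix
\section{Hardness of Periodic Formulas}\label{apx:formula}

This section proves Lemma~\ref{lem:formula}.
We begin with two observations.

First, a clause can be restricted to a nonempty \emph{window} $\{a,\dots,b-1\}\subseteq[N]$.
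Introduce a variable $g$ together with a clause that consists of one positive occurrence of $g$ with offset zero.
This forces $x_g\equiv1$.
Now add to the given clause two negative occurrences of $g$ with offsets $-a$ and $N-b$.
Both have value zero for $\theta$ inside the window, and one of them has value one for every other $\theta\in[N]$.

Second, call a formula \emph{Horn} if each clause has at most one positive occurrence.
Windows preserve this property.
If $x$ satisfies a Horn formula, then so does $\lfloor x\rfloor$.
Indeed, a negative occurrence of positive value has value one after rounding.
If all negative occurrences of a clause have value zero at $\theta$, then its positive occurrence has value one at $\theta$, before and after rounding.
It therefore suffices to prove that integral satisfiability is $\NEXP$-hard in general and $\EXP$-hard for Horn formulas.

Consider a language in $\NEXP$.
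There is a deterministic one-tape machine such that a string $z$ is in the language if and only if the machine accepts $z$ followed by some witness in $\{0,1\}^{B}$.
We assume that $z$ ends with a separator and that the machine halts within $K\ge|z|+B$ steps on every witness.
The numbers $B$ and $K$ are at most exponential in a polynomial of $|z|$ and can be computed in polynomial time.
For a language in $\EXP$, we take $B=0$.

We write the computation as a tableau with rows $0,\dots,K$ and $S=2K+5$ columns, numbered from zero.
The input starts in column $K+2$, and a halting configuration is repeated.
Then the first two and the last two columns always stay blank.
Each cell holds an element of a finite alphabet $\Gamma$, namely a tape symbol together with the state if the head is there.
The content of a cell is a fixed function $\varphi\colon\Gamma^3\to\Gamma$ of the three cells above it.

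Give the cell in row $i$ and column $j$ the index $\theta=iS+j$, and let $N=(K+1)S$.
For every $\theta\ge S+1$, the content of cell $\theta$ is $\varphi$ applied to the cells $\theta-S-1$, $\theta-S$ and $\theta-S+1$.
This is also true in the first and the last column, where all four cells are blank.
We use one variable $X_\alpha$ for each $\alpha\in\Gamma$ and the following clauses.
\begin{enumerate}
\item For all $\alpha,\beta,\eta\in\Gamma$, the clause
$\neg X_\alpha(\theta-S-1)\vee\neg X_\beta(\theta-S)\vee\neg X_\eta(\theta-S+1)\vee X_{\varphi(\alpha,\beta,\eta)}(\theta)$.
\item For the cells $0,\dots,S$ outside the witness, positive unit clauses that prescribe their content. This takes one window for each symbol of $z$ and two windows of blanks.
\item If $B>0$, the clause $X_0(\theta)\vee X_1(\theta)$ on the window that holds the witness.
\item For each $\alpha\in\Gamma$ that contains the rejecting state, the clause $\neg X_\alpha(\theta)$.
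\end{enumerate}
The formula can be built in polynomial time, and it is Horn if $B=0$.

If the machine accepts with some witness, we set $X_\alpha(\theta)=1$ exactly when cell $\theta$ holds $\alpha$.
This satisfies all clauses.
Conversely, consider an integral satisfying assignment.
By the third clause, we can choose for each witness cell $\theta$ a bit $\alpha$ with $X_\alpha(\theta)=1$.
In the tableau for this witness, induction on $\theta$ using the first two groups of clauses shows that $X_\alpha(\theta)=1$ whenever cell $\theta$ holds $\alpha$.
By the last group, no cell contains the rejecting state, so the machine accepts. \qed

\end{document}
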